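\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\fint}[1]{[\![#1]\!]}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\large Adiabatic preparation of the ground state of}\\
{\large the Hubbard chain in polynomial time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the ground state of the repulsive one-dimensional Hubbard model is reached from the Fermi sea by a linear ramp of the interaction, in a time that is polynomial in the number of sites, the coupling and the inverse error. The result holds for rings with closed shells, uniformly in the filling, and gives deterministic quantum circuits of polynomial size. No assumption on the spectral gap is made, and the same method prepares exponentially many excited eigenstates. The proof combines an asymptotic solution of the time-dependent Schr\"odinger equation, built from the off-shell Bethe ansatz, with a polynomial bound on the inverse of the Gaudin matrix.
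\end{abstract}

\centerline{Keywords: Hubbard Model, Bethe Ansatz, Adiabatic State Preparation}

\section{Introduction}

The Hubbard chain is a basic model of interacting electrons and a standard benchmark for quantum simulation. Its Hamiltonian on $L$ sites is,
\begin{equation}
H(U)=-\sum_{n=1}^{L}\sum_{\sigma=\uparrow,\downarrow}\left(c^\dagger_{n\sigma}c_{n+1,\sigma}+c^\dagger_{n+1,\sigma}c_{n\sigma}\right)+U\sum_{n=1}^{L}c^\dagger_{n\uparrow}c_{n\uparrow}c^\dagger_{n\downarrow}c_{n\downarrow}.
\label{ham}\end{equation}
Lieb and Wu \cite{LW} solved it by the nested Bethe ansatz of Gaudin and Yang \cite{YA}, see \cite{EF} for a review. Goldbaum \cite{GO} later proved the existence of real solutions of their equations on finite rings and related them to the ground state. The solution gives the energy in a simple form. Each amplitude of the eigenvector, however, is a sum of factorially many terms, and it is natural to ask whether the state itself can be produced efficiently on a quantum computer.

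General theory does not answer this question. Ground states of chains with a uniform gap can be found in polynomial time \cite{LVV}, but the Hubbard chain is gapless, and without a gap the one-dimensional problem is QMA-hard in general \cite{AG}. Circuits read off from the Bethe ansatz \cite{VD,SO,RN} need exponential resources when the number of particles is extensive, apart from special cases such as the folded XXZ chain \cite{RU}.

The usual proposal is to start from free fermions and to switch on the interaction slowly \cite{WE}. Standard bounds on the required time depend on the gap along the path \cite{JRS}. For the half-filled open Hubbard chain, simulations with up to $40$ qubits indicate a polynomial time \cite{VY}. Lutz, Piroli, Styliaris and Cirac \cite{LU} obtain a polynomial time for ground states of the XXZ chain from the gap predicted by the thermodynamic Bethe ansatz, and give numerical evidence for all eigenstates of Richardson-Gaudin models. On the rigorous side, Bravyi, Gosset, Liu and Wong \cite{BG} prepare states of nearly minimal energy for a family of Heisenberg spin models. To our knowledge no polynomial bound has been proved for the Hubbard chain at a fixed $U>0$.

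The aim of this paper is to prove such a bound, for every repulsive coupling and every filling. We do not estimate the gap. Instead we construct the whole adiabatic expansion from the Bethe ansatz, and bound its coefficients crudely, up to a factor that is exponential in a power of $L$. Conservation of the norm and Markov's inequality for polynomials then remove this factor.

Several ingredients have precedents. Integrals of off-shell Bethe vectors solve the quantum Knizhnik-Zamolodchikov equation \cite{RE}, and Tarasov and Varchenko \cite{TV} used their formal expansions, together with a conserved pairing, to compute norms of Bethe vectors. Related integrals solve driven Gaudin magnets \cite{FCG}, and the same difference equation governs driven Kondo and Gross-Neveu models \cite{PA}. Markov's inequality was used to control an asymptotic expansion, in random matrix theory, in \cite{CG}. The main new estimate is a bound on the inverse Gaudin matrix of the Lieb-Wu equations that holds for all $L$ and $U$.

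The paper is arranged as follows. Section \textbf{2} fixes the notation and states the results. In \textbf{3} we construct the adiabatic expansion, and in \textbf{4} we bound the inverse Gaudin matrix. In \textbf{5} we follow the Bethe roots from the free point to arbitrary coupling. The theorems are proved in \textbf{6} and discussed in \textbf{7}. Two technical proofs are given in the appendices.

\section{The Hubbard ring}

\subsection{Conventions}
We take $L\ge3$ and work in the sector with $M\ge1$ electrons of each spin, where $N=2M\le L$. We impose the closed-shell boundary condition,
\begin{equation}
c_{L+1,\sigma}=(-1)^{M-1}c_{1\sigma},
\label{bc}\end{equation}
which for odd $M$ is the periodic one used in \cite{LW,GO}. The letter $C$ denotes positive absolute constants that may change from line to line.

The Jordan-Wigner transformation turns $H(U)$, in this sector, into a sum of two-qubit terms on two rings of $L$ qubits, with non-positive off-diagonal entries. By the Perron-Frobenius theorem the normalized ground state $\Omega(U)$ is unique up to a phase. Every spin multiplet meets our sector, so $\Omega(U)$ has the lowest energy of all $N$-electron states.

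Let $Q=\{q_1<\dots<q_M\}$ be a set of momenta with $e^{iq_aL}=(-1)^{M-1}$. We write $|Q\rangle$ for the normalized Slater determinant in which each $q_a$ is doubly occupied. With $J_a=a-\frac{M+1}{2}$, we consider two cases:
\begin{itemize}
\item[(F)] $q_a=2\pi J_a/L$, so that $|Q\rangle=\Omega(0)$ is the Fermi sea.
\item[(X)] $Q$ is any set with $|q_a|\le \frac{\pi}{2}-\frac{2\pi M}{L}$ for all $a$.
\end{itemize}

\subsection{The main results}
\begin{theorem}\label{T1}
Let $v>0$, and let $\Psi(t)$ solve $i\partial_t\Psi=H(vt)\Psi$ with $\Psi(0)=\Omega(0)$. Then for every $t\ge0$, with $U=vt$,
\begin{equation*}
\min_{\vartheta\in\mathbb R}\left\|\Psi(t)-e^{i\vartheta}\Omega(U)\right\|\le v\,\big(L(1+U)\big)^{C}.
\end{equation*}
\end{theorem}

\begin{theorem}\label{T2}
In case (X) there is a continuous family $\Omega_Q(U)$, $U\ge0$, of unit eigenvectors of $H(U)$ with $\Omega_Q(0)=|Q\rangle$ and the following property. Let $v>0$ and $0<U_0\le1$, and let $\Psi(t)$ solve $i\partial_t\Psi=H(U_0+vt)\Psi$ with $\Psi(0)=|Q\rangle$. Then for every $t\ge 0$, with $U=U_0+vt$,
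\begin{equation*}
\min_{\vartheta\in\mathbb R}\left\|\Psi(t)-e^{i\vartheta}\Omega_Q(U)\right\|\le L^C\sqrt{U_0}+v\left(\frac{L(1+U)}{U_0}\right)^{C}.
\end{equation*}
\end{theorem}

\begin{corollary}\label{COR}
For $U\ge0$ and $0<\delta<1$, each of the states $\Omega(U)$ and $\Omega_Q(U)$ is prepared, up to a phase and an error $\delta$ in norm, by a circuit of at most $(L(1+U)/\delta)^C$ one- and two-qubit gates on $2L$ qubits. The circuit uses no measurements, and it can be computed classically in time polynomial in $L$, $U$ and $1/\delta$.
\end{corollary}

\textbf{Remark.} Letting $v\to0$ and then $U_0\to0$ in Theorem \ref{T2} shows that the $\Omega_Q(U)$ are mutually orthogonal. For $M=\lfloor L/8\rfloor$ there are at least $2^{M}$ of them, in an energy range of size $O(L(1+U))$. Hence most of them are exponentially close in energy to another level. We also note that for even $L$ the particle-hole transformations \cite{EF} extend Theorem \ref{T1} to $N>L$, and to the attractive model at half filling.

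\subsection{The Lieb-Wu equations}
We use the parameter $s=2/U$ and the functions,
\begin{equation*}
\begin{array}{ll}
\theta_1(t)=2\arctan 2t, & K_1(t)=\theta_1'(t)=1/(t^2+\tfrac14),\\[2pt]
\theta_2(t)=2\arctan t, & K_2(t)=\theta_2'(t)=2/(t^2+1).
\end{array}
\end{equation*}
Given the $5M$ variables $u=(k_1,\dots,k_N;x_1,\dots,x_N;\lambda_1,\dots,\lambda_M)$ we put,
\begin{equation*}
\begin{gathered}
\Theta(x)=\sum_a\theta_1(x-\lambda_a),\qquad z(k)=Lk+\Theta(s\sin k),\\
Z(\lambda)=\sum_j\theta_1(\lambda-x_j)-\sum_a\theta_2(\lambda-\lambda_a).
\end{gathered}
\end{equation*}
The Lieb-Wu equations are,
\begin{equation}
x_j=s\sin k_j,\qquad z(k_j)=2\pi I_j,\qquad Z(\lambda_a)=2\pi J_a.
\label{LWE}\end{equation}
To the set $Q$ we attach the quantum numbers,
\begin{equation*}
I_{2a-1}=\frac{Lq_a}{2\pi}+J_a-\frac12,\qquad I_{2a}=I_{2a-1}+1.
\end{equation*}
They lie in $\mathbb Z+\frac12$ and are strictly increasing. In case (F) they equal $I_j=j-\frac{N+1}{2}$.

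Let $Y_r$ be a primitive of $\theta_r$. The solutions of Eq. (\ref{LWE}) are the critical points of,
\begin{equation}
\begin{split}
\Phi(u)={}&\sum_j\big[L(s\cos k_j+k_jx_j)-2\pi I_jx_j\big]-2\pi\sum_aJ_a\lambda_a\\
&+\sum_{a,j}Y_1(\lambda_a-x_j)-\sum_{a<b}Y_2(\lambda_a-\lambda_b).
\end{split}
\label{phase}\end{equation}
We call the Hessian $\mathcal G$ of $\Phi$ at a solution the \textit{Gaudin matrix}. The energy of a solution is $E=-2\sum_j\cos k_j$.

\section{The adiabatic expansion}\label{SEC3}

\subsection{Matching conditions}
Let $F$ be a function of $n\in\mathbb Z^N$ with values in $(\mathbb C^2)^{\otimes N}$, having $M$ down spins. Let $T_j$ shift $n_j$ by one, let $\Pi_j$ exchange the spins $j$ and $j+1$, and put $H_0=-\sum_j(T_j+T_j^{-1})$. We consider the conditions,
\begin{align}
(1+\Pi_j)F&=0\quad\text{at } n_j=n_{j+1},\label{C1}\\
\left[T_j+T_{j+1}^{-1}+\Pi_j(T_{j+1}+T_j^{-1})+U\right]F&=0\quad\text{at } n_j=n_{j+1},\label{C2}\\
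F_{\sigma_2\dots\sigma_N\sigma_1}(n_2,\dots,n_N,n_1+L)&=(-1)^{M}F_{\sigma_1\dots\sigma_N}(n).\label{C3}
\end{align}
If Eq. (\ref{C1}) holds, there is a unique antisymmetric wave function $\hat F$ that agrees with $F$ for $n_1\le\dots\le n_N$. Its restriction to $\{1,\dots,L\}^N$ is a state $|F\rangle$ of the ring, with squared norm $\frac{1}{N!}\sum|\hat F|^2$.

If all three conditions hold, then,
\begin{equation}
H(U)|F\rangle=|H_0F\rangle.
\label{free}\end{equation}
To see this, take an ordered configuration with at most two particles per site. A hop destroys the order only if $n_j=n_{j+1}$ and particle $j$ moves right or particle $j+1$ moves left. By antisymmetry, these two hops and the interaction contribute $[\Pi_j(T_{j+1}+T_j^{-1})+U]F$, which equals $-(T_j+T_{j+1}^{-1})F$ by Eq. (\ref{C2}). Eq. (\ref{C3}) with $n_1=0,1$ shows that the values of $\hat F$ on the sites $0$ and $L+1$ obey Eq. (\ref{bc}).

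\subsection{The off-shell wave function}
We use the nested Bethe wave function \cite{YA,EF}, but treat $k$, $x$ and $\lambda$ as independent variables,
\begin{equation}
F(n)=\sum_{P\in S_N}\sgn(P)\,A(x_{P1},\dots,x_{PN})\,e^{i\sum_jk_{Pj}n_j},
\label{wave}\end{equation}
\begin{equation}
A_{\sigma}(x)=\sum_{y}\ \prod_{\substack{a<b\\ y_a>y_b}}\left(-e^{-i\theta_2(\lambda_a-\lambda_b)}\right)\prod_{a}\frac{\prod_{l<y_a}\left(-e^{i\theta_1(\lambda_a-x_l)}\right)}{\lambda_a-x_{y_a}+\frac i2}.
\label{amp}\end{equation}
Here $y$ runs over the bijections from $\{1,\dots,M\}$ to the positions of the down spins in $\sigma$. The function $F$ does not depend on $s$.

Let $A'$ be obtained from $A$ by exchanging $x_j$ and $x_{j+1}$. Yang's exchange relation reads,
\begin{equation}
\begin{split}
(1+\Pi_j)(A'-A)&=0,\\
(1-\Pi_j)(A'-A)&=i(x_j-x_{j+1})(1-\Pi_j)(A'+A).
\end{split}
\label{exch}\end{equation}
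We check it in our normalization. Roots placed away from $j$ and $j+1$ contribute factors that are symmetric in $x_j,x_{j+1}$. If one root $\lambda$ is placed at $j$ or $j+1$, the two amplitudes are $\lambda-x_{j+1}+\frac i2$ and $\lambda-x_j-\frac i2$, up to a common symmetric factor, and these satisfy Eq. (\ref{exch}). If two roots are placed there, their two orders add up to a symmetric factor times,
\begin{equation*}
(t-i)(\lambda_a-x_{j+1}+\tfrac i2)(\lambda_b-x_j-\tfrac i2)+(t+i)(\lambda_b-x_{j+1}+\tfrac i2)(\lambda_a-x_j-\tfrac i2),
\end{equation*}
where $t=\lambda_a-\lambda_b$. This polynomial is symmetric in $x_j,x_{j+1}$, as required.

The first line of Eq. (\ref{exch}) shows that $F$ satisfies Eq. (\ref{C1}) for all $u$. The other two conditions will hold after integration over $u$.

\subsection{The formal integral}
Let $u(s)$ be a smooth family of real solutions of Eq. (\ref{LWE}) with invertible $\mathcal G$, and let $p$ be a formal real parameter. We define $\Phi_p$ by replacing $Y_r$ in Eq. (\ref{phase}) with $Y_{r,p}=\sum_{m\ge0}B_mp^mY_r^{(m)}/m!$. Here $B_m$ are the Bernoulli numbers, with $B_1=-\frac12$, so that,
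\begin{equation}
Y_{r,p}(t+p)-Y_{r,p}(t)=p\,\theta_r(t).
\label{bern}\end{equation}
Let $\rho$ be the difference between $\Phi$ and its second order Taylor polynomial at $u(s)$. For a smooth function $X(u)$, or a power series in $p$ of such functions, we put,
\begin{equation}
\fint{X}=|\det\mathcal G|^{-1/2}\,e^{\frac{ip}{2}\partial\cdot\mathcal G^{-1}\partial}\left[e^{i\rho/p}\,e^{i(\Phi_p-\Phi)/p}X\right]_{u=u(s)}.
\label{formal}\end{equation}
This is a formal power series in $p$, because $\rho$ vanishes to third order.

By the stationary phase theorem \cite[Theorems 7.7.5 and 7.7.6]{HO}, the series $e^{i\Phi(u(s))/p}\fint X$ is the asymptotic expansion for $p\downarrow0$ of a constant times $p^{-5M/2}\int e^{i\Phi_p/p}X\,du$, locally uniformly in $s$. In the integral a smooth cutoff around $u(s)$ is understood, and all series are truncated at an arbitrarily high order. Therefore we may integrate by parts, translate $u$ by $p$ times a constant vector, and differentiate in $s$, just as for an ordinary integral with weight $e^{i\Phi_p/p}$.

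\begin{proposition}\label{P1}
The vectors defined by $|\fint F\rangle=\sum_{m\ge0}p^m\psi_m(s)$ satisfy, with $H=H(2/s)$,
\begin{equation}
(H-E)\psi_0=0,\qquad i\,\partial_s\psi_m=\frac L2(H-E)\psi_{m+1}.
\label{rec}\end{equation}
Moreover, $\sum_{l=0}^m\langle\psi_l,\psi_{m-l}\rangle$ is independent of $s$ for every $m$.
\end{proposition}
\textbf{Proof.} We first verify Eq. (\ref{C2}) for $\fint F$. Pair the terms of Eq. (\ref{wave}) that differ by the exchange of $l=Pj$ and $l'=P(j+1)$. At $n_j=n_{j+1}$ they have the same exponential factor. By Eq. (\ref{exch}) their contribution to Eq. (\ref{C2}) is this factor times,
\begin{equation*}
\sgn(P)\,\frac is\Big[(s\sin k_l-x_l)-(s\sin k_{l'}-x_{l'})\Big](1-\Pi_j)(A+A').
\end{equation*}
The square bracket equals $-L^{-1}(\partial_{k_l}-\partial_{k_{l'}})\Phi_p$, and the other factors depend on $k_l,k_{l'}$ only through their sum. The integrand is thus a total derivative.

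We turn to Eq. (\ref{C3}). We compare a term on the right side, in which the pair $(k_j,x_j)$ comes first, with the term on the left side in which it has been moved to the end. The signs of the two permutations differ by $(-1)^{N-1}=-1$. Omitting these signs, we call the terms $X_{\rm first}$ and $X_{\rm last}$, and we must show that $\fint{X_{\rm last}}=(-1)^{M-1}\fint{X_{\rm first}}$.

If $\sigma_1=\,\uparrow$, then for some $X_0$ independent of $x_j$,
\begin{equation*}
X_{\rm last}=e^{iLk_j}X_0,\qquad X_{\rm first}=X_0\prod_a\left(-e^{i\theta_1(\lambda_a-x_j)}\right).
\end{equation*}
By Eq. (\ref{bern}), the translation $x_j\to x_j-p$ multiplies $e^{i\Phi_p/p}$ by $e^{-iLk_j+2\pi iI_j}\prod_ae^{i\theta_1(\lambda_a-x_j)}$. The claim follows from $e^{2\pi iI_j}=-1$.

If $\sigma_1=\,\downarrow$, we fix the root $\lambda_b$ placed on this spin. Then,
\begin{align*}
X_{\rm last}&=e^{iLk_j}X_0\prod_{l\ne j}\left(-e^{i\theta_1(\lambda_b-x_l)}\right)\prod_{a>b}\left(-e^{-i\theta_2(\lambda_b-\lambda_a)}\right),\\
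X_{\rm first}&=X_0\prod_{a\ne b}\left(-e^{i\theta_1(\lambda_a-x_j)}\right)\prod_{a<b}\left(-e^{-i\theta_2(\lambda_a-\lambda_b)}\right),
\end{align*}
where $X_0$ depends on $\lambda_b$ and $x_j$ only through their difference. We translate both by $-p$. By Eq. (\ref{bern}), the change of $e^{i\Phi_p/p}$ cancels the exponentials displayed in $X_{\rm last}$ and creates those displayed in $X_{\rm first}$, together with the factor $e^{2\pi i(I_j+J_b)}=(-1)^M$. The two lines contain $N-1+2(M-1)$ explicit minus signs in total, so the result is again $(-1)^{M-1}$.

Finally, $-\partial_s\Phi_p\,F=\frac L2H_0F$ and $\frac{d}{ds}\Phi(u(s))=-\frac L2E$. Hence $ip\,\partial_s\fint F=\frac L2(H_0-E)\fint F$, and Eq. (\ref{free}) gives Eq. (\ref{rec}). Since $H-E$ is Hermitian, the squared norm of the series has zero derivative in $s$. $\square$

\section{The Gaudin matrix}\label{SEC4}
We call a real solution of Eq. (\ref{LWE}) \textit{regular} if the $k_j$ and the $\lambda_a$ are strictly increasing. In case (F) we require in addition that,
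\begin{equation*}
k_{N+1-j}=-k_j,\quad \lambda_{M+1-a}=-\lambda_a,\quad k_N<\pi,\quad z'\ge0\ \text{ on }[k_1,k_N].
\end{equation*}
In case (X) the bound $|\Theta|<\pi M$ gives $L|k_j|<L\max_a|q_a|+2\pi M$, so all $|k_j|<\pi/2$. In this section we fix $s>0$ and a regular solution.

\subsection{Positive weights}
We introduce the rational function $W$ and the $\lambda\lambda$-block $G$ of $\mathcal G$,
\begin{equation*}
W(t)=\frac{\prod_j(t-x_j)}{\prod_a\left((t-\lambda_a)^2+\frac14\right)},\qquad G_{ab}=\delta_{ab}Z'(\lambda_a)+K_2(\lambda_a-\lambda_b).
\end{equation*}
Put $\mathcal M(\lambda)=\pi\sum_a\sgn(\lambda-\lambda_a)$. Adding the arguments of the factors of $W$ we find, for real $\lambda\ne\lambda_a$,
\begin{equation}
\arg W(\lambda+\tfrac i2)=\tfrac12\big(\mathcal M(\lambda)-Z(\lambda)\big)\pmod{2\pi}.
\label{argW}\end{equation}

\begin{proposition}\label{P2}
There are numbers $0<w_a\le M(1+s^2)$ such that,
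\begin{equation}
W(t)=1-\sum_aw_aK_1(t-\lambda_a),\qquad \sum_bG_{ab}w_b=2.
\label{weights}\end{equation}
\end{proposition}
\textbf{Proof.} Since $Z(\lambda_a)=2\pi J_a$, the difference $\mathcal M-Z$ tends to $\pm\pi$ as $\lambda\to\lambda_a\pm0$. By Eq. (\ref{argW}) the residue of $W$ at $\lambda_a+\frac i2$ is $iw_a$ with $w_a>0$. The first identity is then the partial fraction expansion of $W$. Comparing the terms $t^{-2}$ of $\log W$ at infinity gives,
\begin{equation*}
\sum_aw_a=\frac12\sum_jx_j^2-\sum_a\lambda_a^2+\frac M4\le M(1+s^2).
\end{equation*}
Next, $(\lambda-\lambda_a)W(\lambda+\frac i2)=iw_a+(\lambda-\lambda_a)W_a+\dots$, where the first identity gives $\re W_a=1-\frac12\sum_bK_2(\lambda_a-\lambda_b)w_b$. The argument of this function has derivative $-\re W_a/w_a$ at $\lambda_a$. By Eq. (\ref{argW}) this derivative is $-Z'(\lambda_a)/2$, which proves the second identity. $\square$

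\subsection{A quadrature formula}
We now bring in the equations for the $k_j$. On the upper half-plane we define, with the principal branch of the arcsine,
\begin{equation*}
S(t)=-e^{iL\arcsin(t/s)}\prod_a\frac{1+2i(t-\lambda_a)}{1-2i(t-\lambda_a)}.
\end{equation*}
This function satisfies $|S|<1$, tends to zero at infinity, and vanishes at the points $\lambda_a+\frac i2$. For $|k|<\pi/2$ its boundary value at $s\sin k$ is $-e^{iz(k)}$. The function $h=(1+S)/(1-S)$ has positive real part and tends to $1$ at infinity. By the Herglotz theorem there are a real constant $c$ and a positive measure $\omega$ such that,
\begin{equation*}
ih(\xi)=c+2\int_{\mathbb R}\left(\frac1{t-\xi}-\frac t{1+t^2}\right)d\omega(t).
\end{equation*}
This is the Clark measure of $S$ \cite{CL}.

\begin{proposition}\label{P3}
The function $W$ is non-negative on the support of $\omega$. If $|k_j|<\pi/2$, then $\omega$ has an atom of mass $s\cos k_j/z'(k_j)$ at $x_j$. For $a\ne b$,
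\begin{equation}
\int K_1(t-\lambda_a)\,d\omega=1,\qquad\int K_1(t-\lambda_a)K_1(t-\lambda_b)\,d\omega=K_2(\lambda_a-\lambda_b).
\label{quad}\end{equation}
For real $\lambda$ different from all $\lambda_a$,
\begin{equation}
\re\frac{W(\lambda+\frac i2)}{1-S(\lambda+\frac i2)}\ge\frac12.
\label{half}\end{equation}
\end{proposition}
\textbf{Proof.} On $(-s,s)$ the function $ih$ is real and meromorphic. There $\omega$ consists of atoms at the points $t=s\sin k$ with $|k|<\pi/2$ and $z(k)=2\pi I$, $I\in\mathbb Z+\frac12$. The residue gives the mass $s\cos k/z'(k)$.

For $|t|\ge s$ we have $W(t)\ge0$ because $N$ is even. Consider then an atom $t$ as above. Suppose first that all $|k_j|\le\pi/2$, and recall that $z$ increases on $[-\pi/2,\pi/2]$. Since $I$ cannot lie strictly between $I_{2a-1}$ and $I_{2a}$, we have $(t-x_{2a-1})(t-x_{2a})\ge0$ for all $a$, so $W(t)\ge0$. Otherwise we are in case (F) with $k_N>\pi/2$. Then $z$ is strictly increasing on $[k_1,k_N]$ and the $I_j$ are consecutive. Hence $k$ is one of the $k_j$, and $W(t)=0$.

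Let $\varphi$ be a real rational function of order $t^{-2}$ at infinity, with simple non-real poles. The Herglotz representation gives,
\begin{equation*}
\int\varphi\,d\omega=\re\sum_{\operatorname{Im}\xi>0}ih(\xi)\operatorname{Res}_\xi\varphi.
\end{equation*}
The same formula with $h=1$ holds for the measure $dt/2\pi$. Since $h(\lambda_a+\frac i2)=1$, the integrals in Eq. (\ref{quad}) may be computed with $dt/2\pi$, which gives the stated values. For $\varphi(t)=W(t)K_1(t-\lambda)$ the integral against $dt/2\pi$ is $1-\sum_aw_aK_2(\lambda-\lambda_a)=2\re W(\lambda+\frac i2)-1$. The pole at $\lambda+\frac i2$ adds the correction $\re[(h-1)W](\lambda+\frac i2)$. Thus,
\begin{equation*}
0\le\int\varphi\,d\omega=\re\big[(h+1)W\big](\lambda+\tfrac i2)-1,
\end{equation*}
which is Eq. (\ref{half}). $\square$

\subsection{The counting function beyond $k=\pi/2$}
For $|k|\le\pi/2$ we have $z'(k)\ge L$. Near half filling some momenta exceed $\pi/2$, and there the two terms of $z'$ have opposite signs. We control them by inverting the kernel of the Bethe equations at finite $L$, as in \cite{DV}. Eq. (\ref{half}) bounds the finite-size error.

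\begin{proposition}\label{P4}
There is an absolute constant $\gamma>0$ such that $z'\ge\gamma/(1+s)$ on $[k_1,k_N]$.
\end{proposition}
\textbf{Proof.} We may assume case (F) with $k_N>\pi/2$, so that $0<x_N<s$. Let $\kappa(x)=L\arcsin(x/s)$ on $[-s,s]$, extended continuously by constants. We put,
\begin{equation*}
\begin{gathered}
\zeta=\kappa-\Theta,\qquad \mathcal N(x)=\pi\sum_j\sgn(x-x_j),\\
\alpha=2\arg(1-S)\in[-\pi,\pi],\qquad D=2\kappa-\mathcal N-\alpha.
\end{gathered}
\end{equation*}
For $\pi/2\le k\le\pi$ we have $z(k)=\pi L-\zeta(s\sin k)$. Hence $\zeta$ increases on $[x_N,s]$, starting from the value,
\begin{equation*}
D_0=\zeta(x_N)=\pi(L-N+1)\ge\pi.
\end{equation*}

\textit{Step 1: an upper bound on $D$.} For $\pm x>s$ we have $D=\pm\pi(L-N)-\alpha\le D_0$. For $x\ge2s$ we have $|S|\le\frac12$, so that $|\alpha|\le\pi/3$ and $D\le D_0-2\pi/3$.

On $(-s,s)$ the function $\kappa+\Theta-\alpha$ is an odd step function that jumps by $2\pi$ at the atoms of $\omega$. We saw that these atoms are exactly the $x_j$ with $|k_j|<\pi/2$. Therefore, apart from the jump points,
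\begin{equation*}
D(x)=\zeta(x)-\pi\sum_{|k_j|>\pi/2}\sgn(x-x_j),\qquad |x|<s.
\end{equation*}
Let $x=s\sin k$ with $\pi/2<k<k_N$, and let $m$ momenta exceed $k$. The subtracted term is then $2\pi m$, and monotonicity of $z$ places $\zeta(x)$ between $D_0+2\pi(m-1)$ and $D_0+2\pi m$. So $D_0-2\pi\le D\le D_0$ on $(x_N,s)$. Since $D$ is odd, $D\le2\pi-D_0\le D_0$ on $(-s,-x_N)$. On $(-x_N,x_N)$ we have $D=\zeta$. Altogether, almost everywhere,
\begin{equation}
D\le D_*-\frac{2\pi}{3}\mathbf 1_{x\ge2s},\qquad D_*=\max_{[-x_N,x_N]}\zeta\ \ge D_0.
\label{Dbound}\end{equation}

\textit{Step 2: an exact equation for $\zeta$.} Let $\mathcal P_r=K_r/2\pi$, the Poisson kernel at height $r/2$. Then $\Theta=\mathcal P_1*\mathcal M$ and $Z=\mathcal P_1*\mathcal N-\mathcal P_2*\mathcal M$. Since $\arg(1-S)$ is bounded and harmonic, $(\mathcal P_1*\alpha)(\lambda)=2\arg(1-S(\lambda+\frac i2))$. We put,
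\begin{equation*}
\beta=\mathcal M-Z-\mathcal P_1*\alpha=\mathcal M+\mathcal P_2*\mathcal M-\mathcal P_1*(\mathcal N+\alpha).
\end{equation*}
Eqs. (\ref{argW}) and (\ref{half}) give $\cos(\beta/2)>0$ away from the $\lambda_a$. The function $\beta$ is continuous there and tends to $\pm\pi$ at $\lambda_a\pm0$. It follows that $|\beta|\le\pi$ everywhere.

The kernel $\Gamma(x)=1/(2\cosh\pi x)$ satisfies $\Gamma+\Gamma*\mathcal P_2=\mathcal P_1$, as one sees by Fourier transformation. With $R=\Gamma*\mathcal P_1$ we obtain $\Gamma*\beta=\Theta-R*(\mathcal N+\alpha)$, that is,
\begin{equation}
\zeta=\zeta_0+R*D-\Gamma*\beta,\qquad\zeta_0=\kappa-2R*\kappa.
\label{exact}\end{equation}

\textit{Step 3: the driving term.} The Fourier transform of $\kappa'$ is $\pi L\,\mathrm J_0(s\nu)$, where $\mathrm J_0$ is the Bessel function, and that of $R$ is $(1+e^{|\nu|})^{-1}$. Hence,
\begin{equation*}
\zeta_0(x)=L\int_0^\infty \mathrm J_0(s\nu)\tanh\frac\nu2\,\frac{\sin\nu x}{\nu}\,d\nu.
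\end{equation*}
We insert $\tanh\frac\nu2=\sum_{m\text{ odd}}4\nu/(\nu^2+m^2\pi^2)$, with $m>0$, and use the classical integral,
\begin{equation*}
\int_0^\infty\frac{\mathrm J_0(s\nu)\sin\nu x}{\nu^2+\mu^2}\,d\nu=\frac{\sinh\mu x}{\mu}\int_s^\infty\frac{e^{-\mu y}\,dy}{\sqrt{y^2-s^2}},\qquad|x|<s,\ \mu>0.
\end{equation*}
It follows that on $(-s,s)$ the function $\zeta_0$ is a series in $\sinh m\pi x$, $m\ge1$, with positive coefficients. In particular $\zeta_0'\ge\pi\zeta_0$ there.

\textit{Step 4: a differential inequality.} The kernel $\tau=\pi\Gamma-\Gamma'=\pi\Gamma\,(1+\tanh\pi x)$ is positive and has integral $\pi/2$. The same holds for $\pi R-R'=\tau*\mathcal P_1$. Because of the tail of $\mathcal P_1$, the mass of the latter kernel on $(-\infty,-3s]$ is at least a positive constant times $1/(1+s)$. We apply $\partial_x-\pi$ to Eq. (\ref{exact}) and use Eq. (\ref{Dbound}) and $\beta\ge-\pi$. For some absolute constant $0<\gamma_0<1$ this gives,
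\begin{equation}
\zeta'(x)\ge\pi\zeta(x)-\frac\pi2(D_*+\pi)+\frac{\gamma_0}{1+s},\qquad|x|<s.
\label{diffineq}\end{equation}
Suppose that $D_*>D_0$. Then $\zeta$ attains the value $D_*$ at an interior point of $[-x_N,x_N]$, where $\zeta'=0$. The right side of Eq. (\ref{diffineq}) is positive at that point, a contradiction. So $D_*=D_0$. On $[x_N,s)$ we have $\zeta\ge D_0\ge\pi$, and hence $\zeta'\ge\gamma_0/(1+s)$.

For $\pi/2<k\le k_N$ and $x=s\sin k$ we have,
\begin{equation*}
z'(k)=L-s|\cos k|\,\Theta'(x)=s|\cos k|\,\zeta'(x).
\end{equation*}
Since $\Theta'\le4M\le2L$, the first expression is at least $L/2$ if $s|\cos k|\le\frac14$. Otherwise the second is at least $\gamma_0/(4+4s)$. The function $z'$ is even, so the proof is complete. $\square$

\subsection{The inverse matrix}
\begin{proposition}\label{P5}
At every regular solution $\mathcal G$ is invertible, and $\|\mathcal G^{-1}\|\le(L(1+s))^C$.
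\end{proposition}
\textbf{Proof.} For $f\in\mathbb R^M$ put $g(t)=\sum_af_aK_1(t-\lambda_a)$. The system $\mathcal G(\dot k,\dot x,f)=(r,r',r'')$ reads,
\begin{equation*}
\begin{gathered}
L(\dot x_j-s\cos k_j\,\dot k_j)=r_j,\qquad L\dot k_j+\Theta'(x_j)\dot x_j-g(x_j)=r_j',\\
(Gf)_a-\sum_jK_1(\lambda_a-x_j)\dot x_j=r_a''.
\end{gathered}
\end{equation*}
The first two equations determine $\dot k_j$ and $\dot x_j$ in terms of $f,r,r'$. The only denominators are $L$ and $z'(k_j)$, so the coefficients are bounded by $(L(1+s))^C$ by Proposition \ref{P4}. What remains is a symmetric system for $f$ with quadratic form,
\begin{equation}
f\cdot Gf-\sum_j\frac{s\cos k_j}{z'(k_j)}\,g(x_j)^2.
\label{form}\end{equation}
We write $f_a=w_a\eta_a$. Eqs. (\ref{weights}) and (\ref{quad}) give,
\begin{align*}
f\cdot Gf&=2\sum_aw_a\eta_a^2-\sum_{a<b}w_aw_bK_2(\lambda_a-\lambda_b)(\eta_a-\eta_b)^2\\
&=\int\Big[\big(1+W(t)\big)\sum_aw_a\eta_a^2K_1(t-\lambda_a)+g(t)^2\Big]d\omega(t)\\
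&\ge\sum_a\frac{f_a^2}{w_a}+\int g^2\,d\omega.
\end{align*}
In the second line we used $\sum_{a<b}\pi_a\pi_b(\eta_a-\eta_b)^2=\sum\pi_a\sum\pi_a\eta_a^2-(\sum\pi_a\eta_a)^2$ with $\pi_a=w_aK_1(t-\lambda_a)$. In the third we used $W\ge0$ on the support of $\omega$.

The atoms of $\omega$ cover the terms of Eq. (\ref{form}) with $|k_j|<\pi/2$. The other terms have $\cos k_j\le0$ and $z'(k_j)>0$, so they only increase the form. Hence the form is at least $\sum_af_a^2/w_a\ge\|f\|^2/(M(1+s^2))$. $\square$

\section{From the free point to arbitrary coupling}

\subsection{The weak coupling limit}
As $s\to\infty$ the momenta $k_{2a-1}$ and $k_{2a}$ merge at $q_a$, and the integrand becomes a scalar multiple of $|Q\rangle$. In this limit the expansion can be bounded with no exponential prefactor.

\begin{proposition}\label{P6}
For large $s$ there is an analytic family $u(s)$ of regular solutions with the following properties.
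\begin{itemize}
\item[(i)] Each $\psi_m(s)$ has a limit $\psi_m(\infty)$. The vector $\psi_0(\infty)$ is a multiple of $|Q\rangle$ of norm at least $e^{-CL^2}$, and $\|\psi_m(\infty)\|\le(mL)^{Cm}\|\psi_0(\infty)\|$ for $m\ge1$.
\item[(ii)] As a function of $\varepsilon=s^{-1/2}$, the vector $\psi_0$ extends holomorphically to a disc $|\varepsilon|\le\varepsilon_0$ with $\varepsilon_0\ge L^{-C}$, on which its norm is at most $e^{CL^2}$.
\end{itemize}
\end{proposition}
The proof is given in Appendix \ref{APPB}.

\subsection{Continuation}
\begin{proposition}\label{P7}
The family $u(s)$ extends to an analytic family of regular solutions for all $s>0$.
\end{proposition}
\textbf{Proof.} At a regular solution $\mathcal G$ is invertible and $z'>0$ on $[k_1,k_N]$. The implicit function theorem therefore continues it to regular solutions for nearby $s$. In case (F) the reflection symmetry is preserved by local uniqueness.

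Suppose that the family has been continued to $(s_*,\infty)$ with $s_*>0$. By Proposition \ref{P5} the derivative $du/ds$ is bounded near $s_*$, so $u(s)$ converges to a solution at $s_*$. Its $k_j$ are distinct, and so are its $\lambda_a$, because their quantum numbers are distinct. In case (F) we have $k_N\ne\pi$, since $z(\pi)=\pi L>2\pi I_N$, and the remaining conditions pass to the limit. The limit is thus regular, and the family extends beyond $s_*$. $\square$

From now on we multiply all the $\psi_m$ by one constant, chosen so that $\psi_0(\infty)=|Q\rangle$. By Proposition \ref{P1},
\begin{equation*}
\Omega_Q(U)=\psi_0(2/U)
\end{equation*}
is a unit eigenvector of $H(U)$, continuous for $U\ge0$. In case (F) the modulus of its overlap with the non-degenerate ground state is continuous, takes only the values $0$ and $1$, and equals $1$ at $U=0$. Hence $\Omega_Q(U)=\Omega(U)$ up to a phase.

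\section{The adiabatic evolution}

\subsection{Polynomial bounds}
Put $\ell=L(1+s)$. Proposition \ref{P5} and Cauchy's estimates give,
\begin{equation}
\|\psi_m(s)\|\le e^{C\ell^2}(m\ell)^{Cm},\qquad m\ge1,
\label{crude}\end{equation}
as we show in Appendix \ref{APPA}. The prefactor arises because we bound the sum in Eq. (\ref{wave}) term by term. We now remove it.

\begin{proposition}\label{P8}
For all $s>0$,
\begin{equation*}
\|\psi_1(s)\|+\|\psi_2(s)\|\le\ell^{\,C},\qquad\big\|\psi_0(s)-|Q\rangle\big\|\le L^Cs^{-1/2}.
\end{equation*}
\end{proposition}
\textbf{Proof.} Fix a constant $C_1\ge1$ that is valid in Eq. (\ref{crude}) and in Proposition \ref{P6}(i). We put,
\begin{equation*}
d=\lceil4C_1\ell^2\rceil,\qquad p_0=\tfrac14(d\ell)^{-C_1},\qquad\Xi(p)=\sum_{m=0}^dp^m\psi_m(s).
\end{equation*}
Let $p$ be real with $|p|\le p_0$. For $m\le d$ we have $\|p^m\psi_m(\infty)\|\le4^{-m}$ and $\|p^m\psi_m(s)\|\le e^{d/4}4^{-m}$. By Proposition \ref{P1}, the terms of degree at most $d$ in $\|\Xi(p)\|^2$ may be evaluated at $s=\infty$. There are at most $d^2$ products of higher degree. Thus,
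\begin{equation*}
\|\Xi(p)\|^2\le\Big(\sum_{m\ge0}4^{-m}\Big)^2+d^2e^{d/2}4^{-d}\le4.
\end{equation*}
Markov's inequality states that the derivative of a polynomial of degree at most $d$ on $[-p_0,p_0]$ is bounded by $d^2/p_0$ times its supremum. Applying it once and twice to $\re\langle\chi,\Xi(p)\rangle$, for unit vectors $\chi$, we obtain $\|\psi_1\|\le2d^2/p_0$ and $\|\psi_2\|\le d^4/p_0^2$.

For the second bound we use Proposition \ref{P6}(ii). On $|\varepsilon|\le\varepsilon_0/4$ the Taylor polynomial of $\psi_0$ of degree $\lceil CL^2\rceil$ approximates both $\psi_0$ and $\partial_\varepsilon\psi_0$ to within $1$. Since $\|\psi_0\|=1$ for $\varepsilon\ge0$, this polynomial is bounded by $2$ on $[0,\varepsilon_0/4]$. Markov's inequality gives $\|\partial_\varepsilon\psi_0\|\le L^C$ on that interval. For $\varepsilon>\varepsilon_0/4$ the claim is trivial. $\square$

\subsection{Proof of the theorems}
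We use the familiar integration by parts of adiabatic theory \cite{KA}. Let $\psi(U)$ be a unit eigenvector with eigenvalue $E(U)$ on $[U_1,U_2]$. Suppose that,
\begin{equation}
\partial_U\psi=(H-E)\chi,\qquad\|\chi\|\le X,\qquad\|\partial_U\chi\|\le X.
\label{cohom}\end{equation}
Let $V(t)$ be the propagator of $H-E$ along $U=U_1+vt$. Then,
\begin{equation*}
\frac d{dt}\Big[V^\dagger(\psi+iv\chi)\Big]=iv^2\,V^\dagger\partial_U\chi.
\end{equation*}
Hence the evolution carries $\psi(U_1)$ to $\psi(U_2)$, up to a phase and an error of at most $v(2+U_2-U_1)X$.

By Eq. (\ref{rec}) and $ds/dU=-s^2/2$, the first relation in Eq. (\ref{cohom}) holds for $\psi=\Omega_Q$ with $\chi=\frac i4Ls^2\psi_1$. Eq. (\ref{rec}) also expresses $\partial_s\psi_1$ through $(H-E)\psi_2$. Proposition \ref{P8} therefore allows us to take,
\begin{equation}
X=\big(L(1+U)/U_0\big)^C\quad\text{on the interval }[U_0,U],\qquad 0<U_0\le1.
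\label{Xbound}\end{equation}
The same proposition gives $\|\Omega_Q(U_0)-|Q\rangle\|\le L^C\sqrt{U_0}$. This proves Theorem \ref{T2}.

For Theorem \ref{T1} we use Eq. (\ref{Xbound}) with $U_0=L^{-2}$, and it remains to treat the interval $[0,L^{-2}]$. The gap of $H(0)$ in our sector is $4\sin\frac{\pi M}L\sin\frac\pi L\ge16M/L^2$, while the interaction lies between $0$ and $UM$. So the gap is at least $15/L^2$ on this interval. The reduced resolvent $\mathcal R$ at the ground state energy, and its derivative in $U$, are then bounded by $L^C$. Choosing $\Omega$ real, we have $\partial_U\Omega=-\mathcal R\,\partial_UH\,\Omega$. Thus Eq. (\ref{cohom}) holds with $\chi=\mathcal R\,\partial_U\Omega$ and $X=L^C$. Adding the errors of the two intervals proves Theorem \ref{T1}. $\square$

\subsection{The quantum circuit}
The Slater determinant $|Q\rangle$ is prepared by $O(L^2)$ efficiently computable gates \cite{WE,JI}. In Theorems \ref{T1} and \ref{T2} we choose $U_0$ and $v$ so that the error is at most $\delta/2$. The duration of the ramp is then $T\le(L(1+U)/\delta)^C$. The Hamiltonian is a sum of $O(L)$ two-qubit terms of norm at most $1+U$. The first order product formula with $r$ steps uses $O(Lr)$ gates and has error $O(L^2(1+U)^2(1+T)^2/r)$. A polynomial value of $r$ makes this at most $\delta/2$, which proves Corollary \ref{COR}. The gates do not depend on the Bethe roots, which enter only in the analysis. $\square$

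\section{Discussion}
We have shown that the simplest adiabatic protocol prepares the ground state of the repulsive Hubbard ring in polynomial time, at every filling with closed shells. As a consequence, the ground state expectation value of any product of fermion operators, of any length, can be estimated to additive error $\delta$ in quantum time polynomial in $L$, $U$ and $1/\delta$.

We have not optimized the exponent, and the value that our proof yields is far larger than the one suggested by the simulations in \cite{VY}. The argument gives no lower bound on the gap. It also leaves open the cases of non-zero magnetization and of open boundaries. The condition $N=2M$ is essential in Section \ref{SEC4}, where it makes $W$ bounded at infinity, so a magnetized version will need a different estimate of the Gaudin matrix. Eigenstates with complex rapidities are a further open case.

\appendix
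\section{Bounds on the formal integral}\label{APPA}
\begin{proposition}\label{P9}
Let $\Lambda\ge5M$ and $\|\mathcal G^{-1}\|\le\Lambda$. Let $\rho$, $\phi_m$ and the vector-valued function $X_0$ be holomorphic on a polydisc of radius $1/\Lambda$, with $|\rho|\le\Lambda$, $|\phi_m|\le m!\Lambda^m$ and $\|X_0\|\le\mathcal A$. Suppose that $\rho$ vanishes to third order at the centre. Then for $m\ge1$ the coefficient of $p^m$ in,
\begin{equation*}
e^{\frac{ip}2\partial\cdot\mathcal G^{-1}\partial}\Big[e^{i\rho/p}X_0\exp\sum_{j\ge1}p^j\phi_j\Big],
\end{equation*}
evaluated at the centre, has norm at most $\mathcal A\,(m\Lambda)^{Cm}$.
\end{proposition}
\textbf{Proof.} Write $X_0\exp\sum p^j\phi_j=\sum p^jX_j$. Summing over the compositions of $j$ gives $\|X_j\|\le\mathcal A\,j!\,(2\Lambda)^j$. The coefficient of $p^m$ is the sum of the terms,
\begin{equation*}
\frac1{l!\,r!}\left(\tfrac i2\partial\cdot\mathcal G^{-1}\partial\right)^l\big[(i\rho)^rX_j\big],\qquad l-r+j=m,\quad 2l\ge3r.
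\end{equation*}
The conditions imply $j\le m$, $r\le2m$ and $l\le3m$, so there are at most $(m+1)(2m+1)$ terms. By Cauchy's estimates each has norm at most $\Lambda^{3l}\,(2l)!\,\Lambda^{2l}\,\Lambda^r\mathcal A\,j!\,(2\Lambda)^j$. $\square$

To prove Eq. (\ref{crude}) we apply this to Eq. (\ref{formal}). Put $\Sigma_m=\sum_{a,j}\theta_1^{(m)}(\lambda_a-x_j)-\sum_{a<b}\theta_2^{(m)}(\lambda_a-\lambda_b)$. Then,
\begin{equation*}
X_0=e^{-i\Sigma_0/2}|F\rangle,\qquad\phi_m=\frac{iB_{m+1}}{(m+1)!}\,\Sigma_m.
\end{equation*}
The functions $\theta_r$ are holomorphic and bounded for $|\operatorname{Im}t|\le\frac38$, and $|B_m|\le m!$. On the polydisc of radius $\frac18$ around the real point $u(s)$ we therefore have $|\phi_m|\le CL^2\,m!\,8^m$ and $|\rho|\le\ell^{\,C}$. There each of the $N!\,M!$ terms of a component of $F$ is bounded by $e^{CL^2}$, so $\|X_0\|\le e^{CL^2}$. By Proposition \ref{P5} we may take $\Lambda=\ell^{\,C}$, and then $|\det\mathcal G|^{-1/2}\le\Lambda^{5M/2}\le e^{C\ell^2}$. The normalizing constant is at most $e^{CL^2}$ by Proposition \ref{P6}(i). This gives Eq. (\ref{crude}).

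\section{Proof of Proposition \ref{P6}}\label{APPB}
\subsection{The critical point}
In both cases (F) and (X) we have $\cos q_a\ge2/L$, and $|\sin q_a-\sin q_b|\ge L^{-2}$ for $a\ne b$. With $\varepsilon=s^{-1/2}$ and $j\in\{2a-1,2a\}$ we substitute,
\begin{equation*}
k_j=q_a+\varepsilon\tilde k_j,\qquad x_j=\frac{\sin q_a}{\varepsilon^2}+\frac{\tilde x_j}\varepsilon,\qquad\lambda_a=\frac{\sin q_a}{\varepsilon^2}+\frac{\tilde\lambda_a}\varepsilon.
\end{equation*}
We work near the point $\tilde u_0$ given by,
\begin{equation*}
\tilde\lambda_a=0,\qquad\tilde x_{2a}=-\tilde x_{2a-1}=\delta_a,\qquad\tilde k_j=\frac{\tilde x_j}{\cos q_a},\qquad\delta_a=\sqrt{\frac{\cos q_a}L}\in[L^{-1},1].
\end{equation*}
Let $t$ be one of the differences $\lambda_a-x_j$ or $\lambda_a-\lambda_b$, $a\ne b$. Then $1/t$ is holomorphic in $(\tilde u,\varepsilon)$ on a polydisc of radius $L^{-C}$ around $(\tilde u_0,0)$. It equals $\varepsilon/(\tilde\lambda_a-\tilde x_j)$ if $t=\lambda_a-x_j$ with $j\in\{2a-1,2a\}$, and it is $O(L^2\varepsilon^2)$ otherwise.

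We write $\theta_r(t)=\pm\pi-2\arctan(r/2t)$, where the sign is that of $t$ for small $\varepsilon>0$. In the gradient of $\Phi$ the constants $\pm\pi$ and $Lq_a$ cancel against the quantum numbers. Hence the gradient with respect to $\tilde u$ is holomorphic and bounded by $L^C$ on this polydisc. At $\varepsilon=0$ it is the gradient of,
\begin{equation*}
\Phi_\infty=\sum_a\ \sum_{j=2a-1,2a}\Big[L\tilde k_j\tilde x_j-\frac L2\tilde k_j^2\cos q_a-\frac12\log(\tilde x_j-\tilde\lambda_a)^2\Big].
\end{equation*}
The point $\tilde u_0$ is critical for $\Phi_\infty$, and the Hessian splits into blocks labelled by $a$. After eliminating the $\tilde k_j$, the block $a$ becomes the positive definite form $\delta_a^{-2}\sum_j[\dot x_j^2+(\dot x_j-\dot\lambda_a)^2]$. So the Hessian and its inverse are bounded by $L^C$.

The contraction mapping principle now gives a locally unique critical point, holomorphic for $|\varepsilon|\le\varepsilon_0$ with $\varepsilon_0\ge L^{-C}$, at which the Hessian obeys bounds of the same form. For small $\varepsilon>0$ it is real and ordered, and all $|k_j|<\pi/2$. In case (F) it is symmetric by uniqueness. It is therefore regular.

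\subsection{The amplitude}
The substitution has Jacobian $\varepsilon^{-M}$. So Eq. (\ref{formal}) keeps its form in the new variables, with $F$ replaced by $\varepsilon^{-M}F$. Each term of Eq. (\ref{amp}) contains $M$ factors $(t+\frac i2)^{-1}$, each divisible by $\varepsilon$. Hence $\varepsilon^{-M}X_0$ is holomorphic on the polydisc, with norm at most $e^{CL^2}$. Together with the bounds on the Hessian this proves (ii).

As $\varepsilon\to0$, the factors $-e^{\pm i\theta_r}$ in Eq. (\ref{amp}) tend to $1$, the factor $e^{-i\Sigma_0/2}$ tends to a constant phase, and every $\phi_m$ tends to zero. The convergence is uniform on the polydisc in $\tilde u$, so all derivatives converge as well. The only surviving terms of $\varepsilon^{-M}F$ are those in which each $\lambda_a$ is placed on $x_{2a-1}$ or on $x_{2a}$. For each such choice the sum over $P$ is a Slater determinant equal to $\pm L^M|Q\rangle$. Changing the choice for one $a$ exchanges two of its rows. Up to a constant phase, the amplitude therefore tends to,
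\begin{equation*}
L^M\prod_a\left(\frac1{\tilde\lambda_a-\tilde x_{2a-1}}-\frac1{\tilde\lambda_a-\tilde x_{2a}}\right)|Q\rangle.
\end{equation*}
Consequently each $\psi_m(s)$ converges to the corresponding coefficient of the formal integral with this amplitude and the phase $\Phi_\infty$.

At $\tilde u_0$ the product equals $\prod_a2/\delta_a\ge1$, and the determinant of the Hessian is at most $L^{CM}$ in modulus. This gives the lower bound on $\|\psi_0(\infty)\|$. On a polydisc of radius $L^{-C}$ the product is at most twice its central value in modulus. Proposition \ref{P9}, with $\phi_m=0$ and $\Lambda=L^C$, then gives $\|\psi_m(\infty)\|\le(mL)^{Cm}\|\psi_0(\infty)\|$. This proves (i). $\square$

\end{document}
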